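\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{introtheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\OO}{\mathcal O}
\newcommand{\V}{\mathcal V}
\newcommand{\G}{\mathcal G}
\newcommand{\J}{\mathcal J}
\newcommand{\bq}{\mathbf q}
\newcommand{\qh}{\hat q}
\newcommand{\eh}{\widehat e}
\newcommand{\Gh}{\widehat\Gamma}
\newcommand{\cc}{\mathsf c}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\ch}{\widetilde{\operatorname{ch}}_z}
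\newcommand{\dbl}[1]{\left\langle\!\left\langle#1\right\rangle\!\right\rangle}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mir}{mir}
\title[Mirror symmetry for contracting symplectic surfaces]
{All-genus mirror symmetry for the Calabi--Yau threefolds of contracting symplectic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $Z$ be a holomorphic symplectic surface with a contracting $\C^*$-action and $H^1(Z,\C)=0$, and give $Y=Z\times\C$ the Calabi--Yau action. From the fixed-point weights of $Z$ we construct a local system with Weyl group monodromy. Its topological recursion computes the equivariant descendant Gromov--Witten theory of $Y$ in all genera. Its integral cycles correspond to equivariant K-classes and realize their Gamma central charges. This extends the type-$D$ theorems of Fang--Lan to star-shaped diagrams of finite, affine and indefinite type, and to surfaces with singular or tangent invariant curves. The condition on $H^1$ is necessary.
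\end{abstract}
\maketitle

\section{Introduction}
Let $Z$ be a smooth connected quasi-projective surface with an effective action of $T=\C^*$. We call $Z$ a \emph{contracting symplectic surface} if $Z^T$ is projective, every point has a limit as $t\to0$, and some nowhere vanishing two-form is a $T$-eigenvector. Write $\nu$ for the weight of the standard character $\mathsf u$. The two tangent weights have the same sum $w\nu$ at all fixed points, so
\[
 Y=Z\times\C_{-w\nu}
\]
is equivariantly Calabi--Yau.

The resolved cotangent bundle of any orbifold line $\PP^1_{a_1,\dots,a_\ell}$ is an example with $w=1$. It contains a star-shaped configuration of $(-2)$-curves, and the ADE resolutions are the cases of finite type. Examples with $w>1$ include the minimal elliptic surfaces $y^2=x^3+t$, $y^2=x^3+tx$ and $y^2=x^3+t^2$ over the $t$-line, with central fibers of Kodaira types II, III and IV.

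The remodeling conjecture \cite{BKMP} predicts that Eynard--Orantin recursion \cite{EO} on the mirror curve computes the Gromov--Witten theory of a toric Calabi--Yau threefold. It is a theorem of Eynard--Orantin \cite{EOBKMP} and Fang--Liu--Zong \cite{FLZ}. For ADE resolutions, the quantum product was found by Bryan--Gholampour \cite{BG}, and Brini--Ma--Strachan \cite{BMS} matched it with the relativistic Toda curves of \cite{BriniE8,BvG}. In type $D$, Fang--Lan--Ma \cite{FLM} proved remodeling for the orbifold, and Brini--Ma \cite{BM} proved the higher-genus McKay correspondence. The closest work to ours is that of Fang--Lan \cite{FL}. They prove remodeling, together with its Gamma-integral refinement, for the resolution of type $D_l$.

We treat every contracting symplectic surface. The mirror is a local system $\mathbb V$ on a punctured $\lambda$-line. It is obtained from the direct images of several explicit rational functions, reglued along a circle by a unipotent map. Its monodromy lies in the Weyl group of a star-shaped diagram, and the mirror curve is the associated cover, which may have infinite degree. Section~\ref{sec:mirror} defines a $\mathbb V$-valued function $y$, a kernel $B$, the recursion differentials $\omega_{g,n}$ and a stationary-phase matrix $R^B$. The mirror map is the value of $y$ at $\lambda=0$. These definitions use only the weights of $Z$. In type $D$ they give the recursion of \cite{FL}; see Remark~\ref{rem:toda}.

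Our first result collects Proposition~\ref{prop:sharp} and Theorems~\ref{thm:zero}, \ref{thm:R}, \ref{thm:desc} and~\ref{thm:free}.
\begin{introtheorem}
Let $Z$ be a contracting symplectic surface. The equivariant quantum cohomology of $Y$ is generically semisimple if and only if $H^1(Z,\C)=0$. In that case it converges near the large-radius limit, the mirror map \eqref{eq:mirror-map} identifies it with the Frobenius structure of the mirror, and the Givental--Teleman calibration of $Y$ satisfies
\[
 R^Y(z)=R^B(z).
\]
For $n>0$ and $2g-2+n>0$, the substitution \eqref{eq:dictionary} turns $\omega_{g,n}$ into the descendant generating function of $Y$. For $g\ge2$ the Gromov--Witten and recursion free energies agree.
\end{introtheorem}

Iritani's Gamma integral structure \cite{Iritani} was related to equivariant oscillatory integrals by Fang \cite{Fang} and to toric remodeling by Fang--Liu--Yu--Zong \cite{FLYZ}. Let $K_Z^T(Y)$ be the equivariant K-group with supports on the zero section $i:Z\to Y$, and put $W=\nu(\log\lambda+\pi iw)$. Our second result collects Proposition~\ref{prop:cycles} and Theorems~\ref{thm:gamma} and~\ref{thm:gamma-desc}.
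\begin{introtheorem}
Suppose $H^1(Z,\C)=0$, and let $\mathcal H^+$ be the integral twisted homology of the mirror, with ends allowed at $\lambda=\infty$. Formula \eqref{eq:mir} defines an isomorphism $\mir_Z:K_Z^T(Y)\to\mathcal H^+$, semilinear for $\mathsf u\mapsto\mathsf q^{-1}$. At $\mathsf q=e^{2\pi i\nu/z}$, the Gamma central charge of $F$ is
\[
 Z_F=-\frac{2\pi iz}{w\nu}\int_{\mir_Z(F)}e^{-W/z}\,dy .
\]
The integrals of the stable $\omega_{g,n}$ over these cycles, multiplied by $(2\pi)^n$, are the Gamma-framed descendant invariants.
\end{introtheorem}

The proof in type $D$ starts from a known genus-zero mirror theorem. Here we must prove one. Associativity, used in the spirit of \cite{KM}, reduces it to special curve classes. The hardest of these are multiples of a possibly singular curve. We determine their invariants from a pole of the $J$-function, an idea that goes back to Givental \cite{GivEq}. On the mirror, the residue is fixed by the convergence of one period.

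We take from \cite{FL} the normalization of the calibration and of the periods at a partial large-radius boundary; see also \cite{BM}. Recursion with values in a reflection local system is due to Milanov \cite{Milanov}. Borot--Eynard \cite{BE} studied related Riemann--Hilbert problems with infinite Weyl groups. The constructions in \cite{DOSS,DNOPS,XZ} go in the opposite direction, producing a spectral curve from a given Frobenius manifold.

\section{The Gromov--Witten theory at large radius}\label{sec:amodel}
We describe the fixed geometry, characterize the quantum product, and record the boundary value of the calibration. Weights are quoted in units of $\nu$. By homogeneity we may treat $\nu$ as a nonzero complex number. Put $\hbar=\nu/z$.

\subsection{Fixed geometry and localization}
The \emph{weight} of a one-dimensional orbit is the order of its stabilizer.
\begin{lemma}\label{lem:geometry}
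Exactly one fixed component $E$, the \emph{center}, has no negative weight. Either $E$ is a point with coprime positive weights $(a,b)$, or it is a curve with weights $(a,b)=(0,1)$. The other fixed points lie on finitely many \emph{arms}. An arm is a chain of orbit closures $E_1,\dots,E_n$, where $E_j$ joins $p_{j-1}$ to $p_j$ and $p_0\in E$. The curve $E_j$ has weight $m_j=m_1+(j-1)w$, and $p_j$ has weights $(-m_j,m_j+w)$. Either $m_1=1$, or $E$ is a point and $E_1$ is the closure of a coordinate axis.
\end{lemma}
\begin{proof}
The Bia\l ynicki-Birula cells \cite{BB} cover $Z$, and exactly one is open. Let $E$ be its fixed component. Then $w>0$. Any fixed curve has normal weight $w$, hence an open cell. Every other fixed point therefore has weights $(-m,m+w)$ with $m>0$. One orbit of weight $m$ ends there and one of weight $m+w$ starts there. Following orbits backwards lowers $m$ by $w$ until we reach $E$.

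The open cell is a line bundle over $E$ or the representation $T_EZ$. Effectiveness gives the conditions on $(a,b)$. In this cell only a coordinate axis can have weight greater than one.
\end{proof}
Call an arm \emph{free} if $m_1=1$, and \emph{axial} otherwise. The first curve of a free arm is called \emph{initial}; it may be singular. The \emph{core curves} are the arm curves, together with $E$ if it is a curve. They are the only complete irreducible invariant curves. Thus the fixed loci of the stable-map spaces are proper, and localization \cite{GP} defines a CohFT $\Omega^Y$ on $H=H_T^*(Y)_{\rm loc}=H^*(Z^T)$ with pairing $\eta$.

Write $1_P$ for the unit of a fixed component $P$. When $E$ is a curve, write $h$ for its point class, extended by zero. A curve class $\beta$ defines a functional $\beta(X)=\int_\beta X=\eta(\beta^\sharp,X)$ on $H$. On an arm,
\begin{equation}\label{eq:edge}
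 X|_{p_{j-1}}-X|_{p_j}=m_j\nu\int_{E_j}X .
\end{equation}

\begin{proposition}\label{prop:sharp}
If $H^1(Z,\C)\ne0$, the quantum product of $Y$ is nowhere semisimple.
\end{proposition}
\begin{proof}
By the cell decomposition, $E$ is a curve of positive genus. Nonconstant fixed maps of genus zero lie in the arms, where $h$ has degree zero by \eqref{eq:edge}. The divisor equation gives $h\star h=h^2=0$.
\end{proof}
A recursion with simple ramification and $dy\neq0$ at the ramification points has a diagonal nondegenerate $\omega_{0,3}$, so it cannot reproduce such a theory. From now on assume $H^1(Z,\C)=0$. Then $E$ is a point or $\PP^1$, and every non-initial core curve is a smooth rational $(-2)$-curve.

Let $D_p$ be the closure of the cell of an arm point $p$. If $E$ is a curve, let $D_E$ be a general fiber of the open cell. These divisors form a basis of $H^2(Z,\mathbb Z)$, and their intersection matrix with the core curves is unitriangular. Hence the core curves form a basis of $H_2(Z,\mathbb Z)$. We use the divisor equation to set $q^\beta=e^{\beta(\tau)}$ for $\tau\in H$. Let $\bq$ be the variables $q_C$ of the arm curves, and put $Q=q_E$. All references to $Q$ and $h$ are omitted when $E$ is a point.

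\subsection{A characterization of the quantum product}
Consider any associative product
\begin{equation}\label{eq:product}
 X\star X'=XX'+\sum_{\beta>0}N_\beta\,q^\beta\,\beta(X)\beta(X')\,\beta^\sharp ,
\end{equation}
summed over nonzero nonnegative combinations of core curves. Its scalar quantum equations are
\begin{equation}\label{eq:qde}
 -z\,\partial_X\partial_{X'}I=\partial_{X\star X'}I,\qquad -z\,\partial_1I=I .
\end{equation}
The Frobenius method gives a unique $H$-valued solution
\begin{equation}\label{eq:J}
 \J=e^{-\tau/z}\Bigl(1+\sum_{\beta>0}J_\beta q^\beta\Bigr),\qquad
 J_\beta=N_\beta\beta^\sharp z^{-2}+O(z^{-3}).
\end{equation}
Each $J_\beta$ is rational in $z$, with poles in $\mathbb Q\nu$. If \eqref{eq:product} converges and $\hbar\notin\mathbb Q$, then $\J$ converges and its components span the solutions. For the quantum product of $Y$ we have $\eta(X,J_\beta)=\langle X/(z(z+\psi))\rangle_{0,1,\beta}$. Let $\Gh=\prod_x\Gamma(1+x/z)$, where $x$ runs over the equivariant Chern roots of $TZ$.

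\begin{proposition}\label{prop:char}
The quantum product of $Y$ is the only associative product \eqref{eq:product} with the following properties.
\begin{enumerate}
\item[(a)] $N_{dC}=-d^{-3}$ for each non-initial core curve $C$.
\item[(b)] $N_\beta=0$ if $\beta=\sum_{j=j_1}^{j_2}d_jE_j$ lies on one arm, $j_1<j_2$, and $0<d_{j_1}<\dots<d_{j_2}$.
\item[(c)] If $C$ is initial with outer end $p$, and $d\ge1$, then $\eta(\Gh,\,1_EJ_{dC}+1_p)$ has no pole at $z=\nu/d$.
\end{enumerate}
\end{proposition}
\begin{proof}
We first check these properties for $Y$. In genus zero the extra line contributes the factor $(-w\nu)^{-1}$. A $(-2)$-curve in $Z$ contributes $w\nu/d^3$ in degree $d$ \cite{BGr,BG}, which gives (a).

For (b) we use an equivariant form of the argument of Abramovich--Bertram and Vakil \cite{AB,Vakil}. Put $j=j_2$. Degenerate $Z$ to the normal cone of $E_j$ and apply the degeneration formula \cite{Li} by localization. The second component is $\mathbb F_2$, relative to a section $D$ with $-K=2D$. A connected rational curve in it with $k$ contact points of total order $e\ge k$ has virtual dimension $e+k-1$. Its relative insertions have degree at most $k$. Since $\mathbb F_2$ is proper, its invariant is a polynomial in $\nu$ of degree at most $1-e$. So $e=1$, and the invariant is nonequivariant.

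Deforming $(\mathbb F_2,D)$ to a quadric with a conic shows that such a curve has degree zero or one over $E_j$. Suppose the part of the map in $Z$ has class $\beta-cE_j$, where $c\le d_j$. It has $d_{j-1}-2(d_j-c)$ contact points, so $c\le d_{j-1}-2(d_j-c)$. This forces $d_j\le d_{j-1}$, proving (b).

For (c) put $z_0=\nu/d$. Among fixed one-pointed maps of class $dC$ marked over $E$, only the irreducible cover $f$ has cotangent weight $-z_0$. Order the weights at the marking as $(a',b')$, so that the saturation of $T\PP^1$ in $f^*TZ$ has weight $a'$ there. This subbundle has weight $-1$ over $p$, and the quotient has weights $b'$ and $w+1$. Thus $H^0(f^*TZ)$ has weights $jz_0$ for $-d\le j\le da'$, and $H^1(f^*TZ)$ has weights $jz_0$ for $db'<j<d(w+1)$. The infinitesimal automorphisms have weights $0$ and $-z_0$. Hence $f$ is a reduced isolated fixed point with $d$ automorphisms. Up to terms regular at $z_0$, its contribution on $Z$ is
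\[
 \frac1d\cdot\frac{(-1)^{d+1}(dw+d-1)!}{d!\,(da')!\,(db')!}\cdot\frac{(da')!\,(db')!}{z(z-z_0)} .
\]
The other term, $\int_Z\Gh1_p=z^{-2}\Gamma(-\hbar)\Gamma((w+1)\hbar)$, has the opposite residue.

Now suppose that two products satisfy (a)--(c). Choose $\beta$ of least total degree for which their coefficients differ, say by $\Delta\ne0$. Take $X\in\ker\beta$ and $X'\notin\ker\beta$. The coefficient of $q^\beta$ in $[X\star,X'\star]=0$ shows that cup product by $X$ commutes with $\beta^\sharp\otimes\beta$. So $\ker\beta$ is a unital subalgebra of codimension one. The elements $X$ with $XH\subset\ker\beta$ form the kernel of its action on $H/\ker\beta$, and are an ideal of $H$ of codimension two. It follows that $\beta$ is proportional to $\int_E$ or to the difference of two characters of $H$.

By \eqref{eq:edge} and positivity, $\beta$ is a multiple of $E$ or is proportional to $\sum_{j_1}^{j_2}m_jE_j$ on one arm. Properties (a) and (b) leave only $\beta=dC$ with $C$ initial. Take $X=X'=1_p$ in \eqref{eq:qde} and restrict to $E$. As $\beta(1_p)=-d/\nu$, the two values of $1_EJ_\beta$ differ by $\Delta\,1_E\beta^\sharp/(z(z-z_0))$. But $\eta(\Gh,1_E\beta^\sharp)=(d/\nu)\,\Gh|_{p_0}$ is nonzero at $z_0$, contradicting (c).
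\end{proof}

\subsection{The calibration at the partial boundary}
Let $e_\alpha$ be the idempotents, with $v_\alpha^2=\eta(e_\alpha,e_\alpha)$. Let $\Psi$ have columns $\eh_\alpha=e_\alpha/v_\alpha$, and let $U$ be the diagonal matrix of canonical coordinates. Write $\delta$ for the differential in the parameters. The matrix $R^Y$ reconstructing $\Omega^Y$ \cite{GivQ,Teleman} satisfies
\begin{equation}\label{eq:flat}
 \delta R=z^{-1}[\delta U,R]-\Psi^{-1}\delta\Psi\,R .
\end{equation}

At $\bq=0$ every fixed map lands in one fixed component, so $\Omega^Y$ is the sum of their twisted theories. If $E$ is a curve, its block is $\PP^1$ twisted by $\OO(-2)_\nu\oplus\OO_{-\nu}$, with the semisimple relation
\begin{equation}\label{eq:block}
 h\star h=\frac{Q}{1-Q}\,(\nu^21_E-2\nu h).
\end{equation}
We use \cite[Lemma~2.2]{FL}: if a flat-unit CohFT over an integral $\mathbb Q$-algebra is split semisimple, with the $v_\alpha$ units of that algebra, then its $R$-matrix has entries in the algebra and commutes with specialization. It applies over $\C((Q^{1/4}))[[\bq]]$ by Hensel's lemma. Hence $R^Y|_{\bq=0}$ is the sum of the block calibrations. For an isolated point $p$ with weights $(a_p,b_p)$, Mumford's formula in the form of \cite{GivQ} gives
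\begin{equation}\label{eq:point-R}
 R_p^Y(-z)=\exp\sum_{j\ge1}\frac{B_{2j}}{2j(2j-1)}
 \bigl(a_p^{1-2j}+b_p^{1-2j}-w^{1-2j}\bigr)\hbar^{1-2j}.
\end{equation}

\section{The mirror curve and its calibration}\label{sec:mirror}
We attach one rational function to the center and the axial arms, and one to each free arm. We then glue them and construct the Frobenius structure.

\subsection{The rational components}
List the center and the points of the axial arms in a row, indexed by $0,\dots,n_0$. Put the arm on the weight-$a$ axis to the left, and let $j_0$ be the index of the center. If $E$ is a curve, take $n_0=j_0=1$ and attach both indices to $E$. Let the free arms have lengths $n_1,\dots,n_\ell$. Put
\[
 \mu_-=a+j_0w,\qquad \mu_+=b+(n_0-j_0)w,\qquad \mu_i=1+n_iw .
\]
On copies $\Sigma_0,\dots,\Sigma_\ell$ of $\PP^1_s$ define
\begin{equation}\label{eq:components}
 \lambda_0=s^{-\mu_-}\prod_{j=0}^{n_0}(s+\kappa_{0j})^w,\qquad
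 \lambda_i=s\prod_{j=1}^{n_i}\Bigl(1+\frac s{\kappa_{ij}}\Bigr)^w\quad(i\ge1).
\end{equation}
Set $\kappa=\kappa_{0j_0}$ and $A=\kappa^b\prod_{j>j_0}\kappa_{0j}^w$. A core curve $C$ between consecutive indices receives the parameter $\qh_C=\kappa_{i,j-1}/\kappa_{ij}$. An initial curve receives $\qh_C=A/\kappa_{i1}$. Write $\hat Q=\qh_E$. All $\qh_C$ are taken small and nonzero.

Let $\epsilon$ denote the collection of ratios
\[
 \kappa_{0j}/\kappa\ \ (j<j_0),\qquad \kappa/\kappa_{0j}\ \ (j>j_0),\qquad A/\kappa_{ij}\ \ (i\ge1).
\]
These are $\hat Q$ and the products $\qh_{E_1}\cdots\qh_{E_j}$ along the arms. In the coordinates $s/\kappa$ on $\Sigma_0$ and $s/A$ on the other components, the functions $\lambda_i/A$ are polynomial in $\epsilon$.

Let $\mathsf m$ be the linear isomorphism sending $(\log\kappa_{ij})$ to the class $\hat\tau\in H$ that equals $\nu\log A$ at a point of $E$ and has degree $\log\qh_C$ on each $C$. Put $A_E=A$ and $A_p=e^{\hat\tau|_p/\nu}$. Let $p$ be an isolated fixed point with parameter $\kappa_p$, and put $\sigma=s/\kappa_p$. By \eqref{eq:edge} and \eqref{eq:components}, for a suitable order of its weights,
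\begin{equation}\label{eq:scale}
 \lambda_i=A_p\,\sigma^{-a_p}(1+\sigma)^w\bigl(1+O(\qh)\bigr),
\end{equation}
with an error holomorphic in $\qh$. There is thus a simple critical point near $\sigma=a_p/b_p$, whose critical value is $A_p$ times a holomorphic unit. If $E$ is a curve, then $\lambda_0=A(1+\sigma)(1+\hat Q/\sigma)$ with $\sigma=s/\kappa$, and the critical values are $u_\pm=A(1\pm\hat Q^{1/2})^2$.

Counting poles of $d\log\lambda_i$ shows that these are all its zeros. Denote the critical values by $u_\alpha$; their number is $\dim H$. We work on the dense open set where they are distinct. The functions $U_\alpha=W(u_\alpha)$ are local coordinates.

\subsection{The glued local system}
The vector bundle
\[
 \V^\circ=\lambda_{0*}\OO(-\infty)\oplus\bigoplus_{i\ge1}\lambda_{i*}\OO/\OO
\]
on $\PP^1_\lambda$ has no cohomology. A section is a tuple $f=(f_i)$ of functions on the sheets. Away from $0,\infty$ and the $u_\alpha$, the locally constant tuples form a local system. With $\tr$ the sum over sheets, it has the nondegenerate form
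\[
 (f,f')=\tr f_0f_0'-\frac{\tr f_0\tr f_0'}{\mu_-}
 +\sum_{i\ge1}\Bigl(\tr f_if_i'-\frac{\tr f_i\tr f_i'}{\mu_i}\Bigr).
\]

Put $M=2^{w+2}|A|$. Call $|\lambda|\le M$ the inner disk and $|\lambda|\ge M$ the outer disk. The central critical values are inner, and all the others are outer.

Since $|\lambda_0|<M/2$ on $|s|=|\kappa|$, an outer fiber of $\Sigma_0$ has $\mu_-$ points inside this circle and $\mu_+$ outside. Let $\iota$ be the indicator function of the former set, and let $\phi(f)$ be the sum of $f_0$ over the latter. Then $(f,\iota)=-\phi(f)$ and $(\iota,\iota)=0$.

For $i\ge1$, let $s_i(\lambda)$ be the inverse branch of $\lambda_i$ through $s=0$. It maps the inner disk onto a disk $\Delta_i$. Let $\varpi$ be the indicator function of $\bigcup_i\Delta_i$, and put $\chi(f)=(f,\varpi)$.

Define $\V$ by cutting $\V^\circ$ along $|\lambda|=M$ and regluing by
\begin{equation}\label{eq:glue}
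 f^\out=\G f^\inn,\qquad \G f=f+\chi(f)\,\iota+\phi(f)\,\varpi .
\end{equation}
The map $\G$ is flat and unipotent, so we also obtain a local system $\mathbb V$. Expanding gives $(\G f,\G f)=(f,f)+(\varpi,\varpi)\phi(f)^2$. Thus the inner form extends to $\mathbb V$, as $(f,f')-(\varpi,\varpi)\phi(f)\phi(f')$ on the outer disk. A section of $\V$ is bounded at $0$ and tends to a multiple of the isotropic vector $\iota$ at $\infty$.

The monodromy at $u_\alpha$ is the reflection in $r_\alpha$, the difference of the indicators of the two colliding sheets. Let $\Lambda$ be spanned by the integral trace-zero functions $r$ on a fiber of $\Sigma_0$, and by $\G^{-1}r'=r'-\chi(r')\iota$ for such functions $r'$ on the other components. Since $(r,\G^{-1}r')=\phi(r)\chi(r')$, this is the root lattice of the star with arms of lengths $\mu_\pm-1$ and $\mu_i-1$. The monodromy acts through its Weyl group. For $w=1$ this star is the dual graph of the core. For Kodaira type II we have $(a,b)=(2,3)$ and $\ell=n_1=1$, and the star is $\widetilde E_8$.

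Let $\mathcal A_\inn$ be the space of bounded holomorphic functions on $|\lambda|<3M/2$. Let $\mathcal A_\out$ consist of those on $|\lambda|>3M/4$ that vanish at infinity. For $\chi\in\mathcal A_\inn$ and $\phi\in\mathcal A_\out$, define piecewise holomorphic functions on $\Sigma_0$ and $\Sigma_i$ by
\[
 G_0\chi=\frac1{2\pi i}\oint_{|s'|=|\kappa|}\frac{\chi(\lambda_0(s'))}{s'-s}\,ds',\qquad
 G_i\phi=-\frac1{2\pi i}\oint_{\partial\Delta_i}\frac{\phi(\lambda_i(s'))}{s'-s}\,ds' .
\]
Using the exterior branch of the first and the interior branch of the second, put
\begin{equation}\label{eq:K}
 K_0\chi=\frac1{2\pi i}\oint_{|s|=|\kappa|}\frac{G_0\chi\;d\lambda_0}{\lambda-\lambda_0},\qquad
 K_1\phi=\sum_{i\ge1}(G_i\phi)(s_i(\lambda)).
\end{equation}

\begin{lemma}\label{lem:RH}
For small $\epsilon$ we have $H^0(\V)=H^1(\V)=0$. Given $\chi^\circ\in\mathcal A_\inn$ and $\phi^\circ\in\mathcal A_\out$, the system
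\begin{equation}\label{eq:system}
 \chi=\chi^\circ+K_1\phi,\qquad \phi=\phi^\circ+K_0\chi
\end{equation}
has a unique solution, given by operators holomorphic in $\epsilon$ at $0$. The unique pair of sections on the two disks with $f^\out-\G f^\inn=\chi^\circ\iota+\phi^\circ\varpi$ is
\begin{equation}\label{eq:solution}
 f_0^\out=G_0\chi,\qquad f_0^\inn=G_0\chi-1_{|s|<|\kappa|}\,\chi(\lambda_0),\qquad f_i=G_i\phi .
\end{equation}
\end{lemma}
\begin{proof}
Rescale so that $A=\kappa=1$, and move $\partial\Delta_i$ to $|s|=2M$. Then $K_0$ and $K_1$ are integrals over fixed circles, so they are bounded and holomorphic in $\epsilon$. If all $A/\kappa_{ij}$ with $i\ge1$ vanish, then $\lambda_i=s$ and $K_1=0$. Hence $1-K_1K_0$ is invertible for small $\epsilon$.

For arbitrary $\chi$ and $\phi$, the pair \eqref{eq:solution} satisfies $f^\out-f^\inn=\chi\iota+\phi\varpi$. It is the only such pair, as $H^0(\V^\circ)=0$. The residue theorem gives $\phi(f)=K_0\chi$. The function $\tr G_i\phi$ has jump $\phi$ and vanishes at infinity, so it is zero on the inner disk. Therefore $\chi(f^\inn)=K_1\phi$, and the prescribed jump is equivalent to \eqref{eq:system}.

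A global section $f$ has this form with $\chi=\chi(f^\inn)$ and $\phi=\phi(f^\out)$, so it is zero. Finally $\det\G=1$ gives $\deg\V=\deg\V^\circ$, and $H^1(\V)=0$ by Riemann--Roch.
\end{proof}

\subsection{The mirror map}
Let $y^\circ$ equal $\log s$ on every component, except on $\Delta_i$, where it equals $\log(s/\lambda_i)$. Let $f$ be the solution \eqref{eq:solution} for
\begin{equation}\label{eq:source}
 \chi^\circ=\sum_{i\ge1}\log\frac{s_i(\lambda)}\lambda,\qquad
 \phi^\circ=\frac1{2\pi i}\oint_{|s|=|\kappa|}\log\Bigl(1-\frac{\lambda_0}\lambda\Bigr)\frac{ds}s .
\end{equation}
By residues, $\phi(y^\circ)\equiv\log\lambda+\phi^\circ$ modulo $\pi i\mathbb Z$. The product of the roots of $\lambda_i=\lambda$ is proportional to $\lambda$. So on the inner disk $\chi(y^\circ)=\chi^\circ-c$, with $c$ independent of $\lambda$. Put
\[
 y^\inn=y^\circ+f^\inn,\qquad y^\out=y^\circ+f^\out-c\,\iota .
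\]
Then \eqref{eq:glue} holds up to flat sections that do not depend on the parameters. Thus $dy$, and the parameter derivative $\delta y$ at fixed $\lambda$, are single-valued with coefficients in $\mathbb V$. Since $\lambda_0$ is monic, $\delta y$ is a section of $\V$ at $\infty$ as well as at $0$.

The value $y(0)$ lies in the space $V_0$ of flat sections invariant around $0$. Up to constant multiples of $\pi i$ its coordinates are the following $t_{ij}$, and we define the mirror map by
\begin{equation}\label{eq:mirror-map}
 \tau=\mathsf m(t),\qquad
 \begin{aligned}
 t_{0j}&=\log\kappa_{0j}+f_0^\inn(-\kappa_{0j}),\\
 t_{ij}&=\log\kappa_{ij}+f_i(-\kappa_{ij})-f_i(0)\quad(i\ge1).
 \end{aligned}
\end{equation}
We identify $V_0$ with $H$ by $\mathsf m$. By Lemma~\ref{lem:RH}, $\tau-\hat\tau$ is a holomorphic function of $\epsilon$. When $\qh_C=0$ for all initial $C$, we have $\chi=0$ and $\tau=\hat\tau$. In particular $\qh\mapsto q$ is biholomorphic at the origin.

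\subsection{Recursion and stationary phase}
For generic $\lambda'$ and $e\in\mathbb V_{\lambda'}$, Lemma~\ref{lem:RH} gives a unique meromorphic section $f_e$ of $\V$ whose only principal part is $e/(\lambda'-\lambda)$. Define $B$ by $(B(\lambda,\lambda'),e)=df_e\,d\lambda'$. For two such sections, the scalar form $(f_e,df_{e'})$ is single-valued and grows more slowly than a simple pole at $0,\infty,u_\alpha$. It is therefore regular there, and the residue theorem shows that $B$ is symmetric.

Near $u_\alpha$ write $W=U_\alpha+\rho^2/2$, and let $r_\alpha$ be $+1$ on the sheet $\rho$. Put $f_{(\alpha)}=\frac12(r_\alpha,f)$, the odd part of $f$ at the critical point. A local frame of $\V$ consists of $\rho r_\alpha$ and flat vectors orthogonal to $r_\alpha$. Writing $f_e$ in this frame shows that $B_{(\alpha\gamma)}$ has singular part $\frac12\delta_{\alpha\gamma}((\rho-\rho')^{-2}+(\rho+\rho')^{-2})d\rho\,d\rho'$. Thus, with $\cc=-i/(w\nu)$,
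\[
 \omega_{0,1}=\cc\,y_{(\alpha)}\,dW,\qquad
 \omega_{0,2}=B_{(\alpha\gamma)}+\frac{\delta_{\alpha\gamma}}2\frac{d\lambda\,d\lambda'}{(\lambda-\lambda')^2}
\]
define a local spectral curve with the standard diagonal pole. Here $y$ is taken holomorphic at the critical point. Writing $\bar p$ for the point $-\rho$, the recursion is
\begin{multline*}
 \omega_{g,n}(p_1,\mathbf p)=\sum_\alpha\Res_{\rho=0}
 \frac{\int_{\bar p}^p\omega_{0,2}(p_1,\cdot)}{2(\omega_{0,1}(p)-\omega_{0,1}(\bar p))}
 \Bigl[\omega_{g-1,n+1}(p,\bar p,\mathbf p)\\
 +\sum{}'\omega_{g_1,|I|+1}(p,p_I)\,\omega_{g_2,|J|+1}(\bar p,p_J)\Bigr].
\end{multline*}
The last sum runs over splittings of $g$ and $\mathbf p$ with no factor $\omega_{0,1}$.

For $k\ge0$ put
\[
 \zeta_k=\frac{(2k-1)!!}{\rho^{2k+1}},\qquad \zeta_{-1-k}=\frac{(-1)^{k+1}\rho^{2k+1}}{(2k+1)!!},
\]
so that $\zeta_{k+1}=-d\zeta_k/dW$ for all integers $k$. Let $\theta_\alpha^k$ be the meromorphic section of $\V$ whose only principal part is $\zeta_kr_\alpha$. The span $\mathcal W$ of these sections is preserved by $d/dW$ and by parameter derivatives. An element $f\in\mathcal W$ is determined by the principal parts of the $f_{(\alpha)}$. Set
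\begin{equation}\label{eq:RB}
 \xi_\alpha=\theta_\alpha^0,\qquad \xi_\alpha^k=\Bigl(-\frac d{dW}\Bigr)^k\xi_\alpha,\qquad
 (\xi_\alpha)_{(\gamma)}=\sum_{m\ge0}(R_m)_{\alpha\gamma}\,\zeta_{-m}.
\end{equation}
Define $R^B(z)=\sum_mR_mz^m$. Equivalently, $R^B_{\alpha\gamma}(-z)$ is the Gaussian expansion of $(2\pi z)^{-1/2}\int e^{-\rho^2/2z}(\xi_\alpha)_{(\gamma)}\,dW$.

On the mirror, put $e_\alpha=\partial/\partial U_\alpha$ and $v_\alpha=\cc\,(dy_{(\alpha)}/d\rho)|_{\rho=0}$. Let $\star^B$ be the product with idempotents $e_\alpha$, and let $\eta^B=-\nu\cc^2(\ ,\ )$ on $V_0$. The next proof follows Dubrovin's treatment of Hurwitz spaces \cite{Dubrovin}.

\begin{proposition}\label{prop:rauch}
Let $\xi$ be the column of the $\xi_\alpha$. Then
\begin{equation}\label{eq:rauch}
 \delta\xi=[R_1,\delta U]\xi-\delta U\frac{d\xi}{dW},\qquad
 \cc\,\delta y=-\sum_\alpha v_\alpha\xi_\alpha\,\delta U_\alpha,\qquad
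 \cc\,\frac{dy}{dW}\equiv\sum_\alpha v_\alpha\xi_\alpha ,
\end{equation}
where the last identity holds modulo a global flat section. The pair $(\star^B,\eta^B)$ is a Frobenius structure with flat coordinate $\tau$ and unit $1$. Moreover $\eta^B(e_\alpha,e_\alpha)=v_\alpha^2\ne0$, and $R^B$ satisfies \eqref{eq:flat}.
\end{proposition}
\begin{proof}
At $u_\gamma$ we have $\partial\zeta_k/\partial U_\gamma=\zeta_{k+1}$. Comparing principal parts in $\mathcal W$ gives the formula for $\delta y$. It also gives $\partial\xi_\alpha/\partial U_\gamma=(R_1)_{\alpha\gamma}\xi_\gamma$ for $\gamma\ne\alpha$. Scaling $\lambda$ and $A$ together at fixed $\qh$ preserves $\xi$ and $dy$. This scaling is generated by $d/dW+\sum_\gamma e_\gamma$, which yields the rest of \eqref{eq:rauch} and $\sum_\gamma e_\gamma=1$. A global flat section is fixed by the reflections, so it is orthogonal to every $r_\alpha$.

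The scalar function $(\xi_\alpha,\xi_\gamma)$ is single-valued, bounded at $0$, and zero at $\infty$. For $\alpha\ne\gamma$ it has at most inverse square-root singularities, which are removable. For $\alpha=\gamma$ its leading term is $2/\rho^2$. Hence
\[
 (\xi_\alpha,\xi_\gamma)=\frac{\delta_{\alpha\gamma}\,u_\alpha}{\nu(\lambda-u_\alpha)} .
\]
Evaluating \eqref{eq:rauch} at $\lambda=0$ gives $e_\alpha=-\cc^{-1}v_\alpha\xi_\alpha(0)$. The mirror map is invertible, so $v_\alpha\ne0$. We obtain $\eta^B(e_\alpha,e_\gamma)=\delta_{\alpha\gamma}v_\alpha^2$ and $\delta\Psi=-\Psi[R_1,\delta U]$. The last identity implies that $\Psi\,\delta U\,\Psi^{-1}$ is closed, so the product has a potential. Expanding the equation for $\delta\xi$ by \eqref{eq:RB} gives \eqref{eq:flat}.
\end{proof}

\subsection{The large-radius expansion}
\begin{proposition}\label{prop:large}
We have $\eta^B=\eta$, and $\star^B$ is a convergent product of the form \eqref{eq:product}. The classes that contain no initial curve contribute
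\begin{equation}\label{eq:trilog}
 \sum_\beta N^B_\beta q^\beta=-\sum_{i\ge0}\sum_{j<j'}\operatorname{Li}_3(e^{t_{ij}-t_{ij'}}).
\end{equation}
\end{proposition}
\begin{proof}
Use the coordinates $U_p$ for isolated $p$, together with $\nu\log A$ and $\log\hat Q$ if $E$ is a curve. They differ from the components of $\tau\in H^*(Z^T)$ by holomorphic functions of $q$. So the Jacobian is holomorphic in $q$ and is the identity at $q=0$. In these coordinates $\star^B$ is a sum of rank-one algebras and, by the formula for $u_\pm$, the algebra \eqref{eq:block} with $\hat Q$ in place of $Q$. Hence $\star^B$ is holomorphic in $q$ and equals the cup product at $q=0$. Having a potential, it is of the form \eqref{eq:product}.

Let $\qh_C\to0$ for all initial $C$. Then $\chi\to0$ and $G_i\phi=O(A/s)$, so $dy\to ds/s$ near each critical point. In this limit $\tau=\hat\tau$, and
\[
 \eta^B(X\star^BX',X'')=\cc^2\sum_\alpha\Res\frac{XW\,X'W\,X''W}{dW}\Bigl(\frac{ds}s\Bigr)^2,
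\]
with derivatives taken at fixed $s$ and residues at the critical points. Take $X=X'=\partial/\partial t_{ij}$ and $X''=\partial/\partial t_{ij'}$ with $j\ne j'$. The other poles are $s=0,\infty$, with constant residues, and $s=-\kappa_{ij}$. The residue theorem gives $(1-\kappa_{ij}/\kappa_{ij'})^{-1}$ plus a constant. Each monomial $q^\beta$ under consideration involves two parameters of one component, so these derivatives prove \eqref{eq:trilog}.

Now let $\bq\to0$. By \eqref{eq:scale}, $v_p^2\to-1/(a_pb_pw\nu^3)=\eta(1_p,1_p)$. For a central curve, $v_\pm^2\to\mp(1\pm Q^{1/2})^2/(2\nu^3Q^{1/2})$. This gives the values $-2\nu^{-3},-\nu^{-2},0$ on $(1_E,1_E),(1_E,h),(h,h)$. These are also the values of $\eta$, since the normal Euler class is $-\nu(\nu-2h)$. Both metrics are constant, so they agree.
\end{proof}

\section{Integral cycles and oscillatory integrals}\label{sec:cycles}
We construct the cycles and express their periods through the series $\J^B$ that \eqref{eq:J} attaches to $\star^B$. No Gromov--Witten theory is used in this section. Contours are described for positive $\kappa_{ij}$ and then transported.

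\subsection{The integral homology group}
Let $\mathcal L$ be the rank-one $\mathbb Z[\mathsf q^{\pm1}]$-local system on $\C^*_\lambda$ with monodromy $\mathsf q^{-1}$. At $\mathsf q=e^{2\pi i\hbar}$ it records the branch of $\lambda^{-\hbar}$. Define $\mathcal H^+$ as the first homology of $\C^*_\lambda$ relative to infinity, with coefficients in $\Lambda\otimes\mathcal L$, where coefficients at $u_\alpha$ are read modulo $r_\alpha$. A \emph{thimble} is a path from $u_\alpha$ to $\infty$ with coefficient $r_\alpha$.

Filter by the sets $|\lambda|\ge c$. Crossing $|u_\alpha|$ attaches a disk around $u_\alpha$ along a boundary arc. The relative homology of this pair is $\ker(\Lambda\to\Lambda/\mathbb Zr_\alpha)\otimes\mathbb Z[\mathsf q^{\pm1}]$, in degree one. So $\mathcal H^+$ is free on any set of thimbles, one for each $\alpha$, that stay in $|\lambda|\ge|u_\alpha|$.

The positive axis of $\Sigma_0$ is the lift of a central thimble. Call it $\Gamma_0$, oriented by increasing $s$. The \emph{neck} of a core curve $C$ is the annulus in the $s$-plane between the two scales whose ratio is $\qh_C$. If $E$ is a curve, let $\Gamma_E$ be the clockwise middle circle of its neck. It covers $[u_-,u_+]$ twice. Up to signs, it is the difference between $\Gamma_0$ and a thimble from $u_-$ running beside it.

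The zeros of $\lambda_i$ belonging to an arm lie in a disk about a pole, bounded by a component of $|\lambda_i|=M$ at the central scale. By Morse theory for $\log|\lambda_i|$, the thimbles of the arm are a basis of the $\mathcal L$-twisted homology of this punctured disk relative to the pole. A second basis is given by nested loops from the pole, one for each curve $C$ of the arm. If $C$ has weight $m$, its loop $\Gamma_C$ consists of two copies of the positive axis between the pole and the neck of $C$, joined by a circle in that neck. One copy has $\arg\lambda=0$ and is oriented by increasing $s$. The other has $\arg\lambda=2\pi m$. Thus $\Gamma_0$ and the $\Gamma_C$ form a basis of $\mathcal H^+$.

For an arm curve $C$ with outer end $p$, let $L_C=\OO(-D_p-\sum c_{p'}D_{p'})$. Here $p'$ runs over the later points of the arm, and the integers $c_{p'}$ make the degree zero on all core curves other than $C$. By \eqref{eq:edge}, $L_C$ has weight $m$ at $p$ and beyond, and weight zero on the other fixed components. If $E$ is a curve, put $L_E=\OO(-D_E)$.

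\begin{proposition}\label{prop:cycles}
The assignment
\begin{equation}\label{eq:mir}
 \mir_Z(i_*\OO_Z)=\Gamma_0,\qquad \mir_Z(i_*L_C)=\Gamma_0-\Gamma_C
\end{equation}
extends to an isomorphism $K_Z^T(Y)\to\mathcal H^+$ with $\mir_Z(\mathsf uF)=\mathsf q^{-1}\mir_Z(F)$.
\end{proposition}
\begin{proof}
D\'evissage identifies $K_Z^T(Y)$ with $K_T(Z)$. By the cell decomposition, the latter is free over $\mathbb Z[\mathsf u^{\pm1}]$ on $\OO_Z$, $\OO_{D_E}$ and the $\OO_{D_p}$. We have $\OO_Z-L_E=\OO_{D_E}$, and $\OO_Z-L_C\equiv\OO_{D_p}$ modulo classes supported on later cells. So \eqref{eq:mir} sends a basis to a basis.
\end{proof}

From here on $\chi$ and $\phi$ denote the solution of \eqref{eq:system} for \eqref{eq:source}. Put $g_0=\log s+G_0\chi$, and $g_i=\log s+G_i\phi$ outside $\Delta_i$. Let $s_-<s_+$ be the positive roots of $\lambda_0=\lambda$, and let $r$ be the coefficient of $\Gamma_0$. Near $\lambda=M$, formula \eqref{eq:solution} gives $(r,y^\inn)=g_0(s_+)-g_0(s_-)+\chi$. By \eqref{eq:system}, its continuation to $\lambda>M$ is
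\begin{equation}\label{eq:outer}
 g_0(s_+)-g_0(s_-)+\sum_{i\ge1}\bigl(g_i(s_i(\lambda))-\log\lambda-\phi\bigr).
\end{equation}

\begin{remark}\label{rem:toda}
Let $w=1$ and let the star have finite type. Continue $y^\inn$ and project it to $\Lambda\otimes\C$, obtaining $\bar y$. Since $(r_\alpha,\bar y)\in2\pi i\mathbb Z$ at $u_\alpha$, the monodromy of $\bar y$ lies in the affine Weyl group. So the fundamental characters of $\exp\bar y$ are entire in $\lambda$. By \eqref{eq:outer}, $\bar y=(\omega,\omega)^{-1}\omega\log\lambda+O(1)$ at infinity, where $\omega$ is the central fundamental weight. Hence the central character is affine in $\lambda$ and the others are constant. This is the degenerate Toda curve of \cite{BvG,BMS}. In type $D$, pairing with a weight of the vector representation turns $\bar y$ into the function $\log\mu$ of \cite{FL}. It turns $B$ into their kernel $B^-$, which has the same poles. Their $2\nu$ is our $\nu$.
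\end{remark}

\subsection{The quantum differential equation}
For $\Gamma\in\mathcal H^+$ put $I_\Gamma=\int_\Gamma\lambda^{-\hbar}dy$, where the form is paired with the coefficient of the cycle. The integral converges and is holomorphic for $\Re\hbar>0$; elsewhere we continue it meromorphically. The start of a thimble may be replaced by one half of a loop around $u_\alpha$. This defines the integrals of $\lambda^{-\hbar}d\xi_\alpha^k$. It also allows differentiation and integration by parts without boundary terms.

\begin{lemma}\label{lem:period-qde}
Each $I_\Gamma$ satisfies \eqref{eq:qde} for the product $\star^B$.
\end{lemma}
\begin{proof}
Put $\Xi=\int_\Gamma\lambda^{-\hbar}\xi\,dW$. By \eqref{eq:rauch},
\[
 \cc I_\Gamma=\sum_\alpha v_\alpha\Xi_\alpha,\qquad
 -z\cc\,\frac{\partial I_\Gamma}{\partial U_\alpha}=v_\alpha\Xi_\alpha,\qquad
 \delta\Xi=[R_1,\delta U]\Xi-z^{-1}\delta U\,\Xi .
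\]
The first two identities give the unit equation and show that the gradient of $I_\Gamma$ is $-(\cc z)^{-1}\Psi\Xi$. The third gives $-z\,\delta(\Psi\Xi)=\Psi\,\delta U\,\Xi$, which is the remaining equation.
\end{proof}

\subsection{Gamma normalization on the components}
For a bundle with equivariant Chern roots $x$, put $\ch=\sum_xe^{-2\pi ix/z}$.
\begin{proposition}\label{prop:periods}
For $F\in K_T(Z)$ and $\hbar\notin\mathbb Q$,
\begin{equation}\label{eq:periods}
 I_{\mir_Z(i_*F)}=\frac{z^2}{\Gamma(w\hbar)}\int_Z\Gh\,\ch(F)\,\J^B .
\end{equation}
The contribution of a fixed component $P$ to the right side is $A_P^{-\hbar}I_P$. Here $I_P$ is holomorphic in $\qh$, apart from a term linear in $\log\hat Q$ when $P$ is a curve. For $\Re\hbar>0$ it is jointly meromorphic in $\hbar$, with at most simple poles at rational values. The coefficients of $1$ and $\log\hat Q$ in $I_E$ are holomorphic in $\epsilon$.
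\end{proposition}
\begin{proof}
Take $\Re\hbar>0$. By \eqref{eq:solution} and \eqref{eq:outer},
\begin{equation}\label{eq:I0}
\begin{split}
 I_{\Gamma_0}={}&\int_0^\infty\lambda_0^{-\hbar}dg_0+\int_{\lambda_0(\kappa)}^M\lambda^{-\hbar}d\chi\\
 &+\sum_{i\ge1}\Bigl(\int_{s_i(M)}^\infty\lambda_i^{-\hbar}dg_i-\int_M^\infty\lambda^{-\hbar}d(\log\lambda+\phi)\Bigr),
\end{split}
\end{equation}
where $dg_0$ is taken piecewise. The integrals in the variable $\lambda$ are $A^{-\hbar}$ times holomorphic functions of $\epsilon$. Cut the others at the points $4^{\pm1}\kappa_{ij}$, and at $2M$ when $i\ge1$. An interval at the scale of $P$ contributes $A_P^{-\hbar}$ times a holomorphic function of $\qh$.

On the neck between scales $\kappa'\ll\kappa''$, the integrand is a multiple of $s^{\mp m\hbar}ds/s$ times a convergent power series in $\kappa'/s$, $s/\kappa''$ and $\qh$. Here $m$ is the weight of the curve, and $m=0$ for $E$. Integrate termwise and assign each endpoint value to the adjacent component. The denominators are $n\mp m\hbar$ with $n\in\mathbb Z$, and the terms with $n=m=0$ produce $\log\hat Q$. The intervals ending at the poles are treated in the same way. This writes $I_{\Gamma_0}=\sum_PA_P^{-\hbar}I_P$ with the stated regularity. In the central coordinates the integrands are series in $\epsilon$, so the same holds for the terms assigned to $E$.

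At $\qh=0$ the central contributions of all but the first integral in \eqref{eq:I0} cancel, because $\chi=0$, $\lambda_i=s$ and $g_i=\log\lambda+\phi$ there. Thus the leading term of $I_P$ is the finite part of the limiting integral at its own scale. For an isolated point, \eqref{eq:scale} gives
\[
 \operatorname{f.p.}\int_0^\infty\frac{\sigma^{a_p\hbar}}{(1+\sigma)^{w\hbar}}\frac{d\sigma}\sigma
 =\frac{\Gamma(a_p\hbar)\Gamma(b_p\hbar)}{\Gamma(w\hbar)}
 =\frac{z^2}{\Gamma(w\hbar)}\int_Z\Gh1_p .
\]
For a central curve, each end of the neck contributes the constant term of $\Gamma(x)\Gamma(\hbar-x)/\Gamma(\hbar)$ at $x=0$. The leading term is therefore
\[
 2\Gamma'(1)-2\frac{\Gamma'(\hbar)}{\Gamma(\hbar)}-\log\hat Q
 =\frac{z^2}{\Gamma(\hbar)}\int_E\frac{\Gamma(1+2h/z)\,\Gamma(1+\hbar-2h/z)}{\nu-2h}\,\hat Q^{-h/z}.
\]

Apply the same subdivision to the loop $\Gamma_C$ of an arm curve of weight $m$. At points beyond $C$ its leading terms are $1-\mathsf q^{-m}$ times those of $\Gamma_0$, and elsewhere they vanish. These factors are the restrictions of $\ch(\OO_Z-L_C)$. The circle $\Gamma_E$ contributes only to $E$, with leading term $-2\pi i$. This matches $\ch(\OO_Z-L_E)=-2\pi ih/z$.

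By Lemma~\ref{lem:period-qde}, each period equals $\int_ZX\J^B$ for a constant $X\in H$. The ratios $A_P/A_{P'}$ are nonconstant monomials, so for irrational $\hbar$ the decomposition by components is unique. The leading terms determine $X$, which proves \eqref{eq:periods} on a basis.
\end{proof}

\section{Comparison of the two theories}\label{sec:comparison}
The period of $\Gamma_0$ supplies the remaining conditions of Proposition~\ref{prop:char}. The calibrations are then compared at $\bq=0$.

\subsection{Genus zero and central charges}
\begin{theorem}\label{thm:zero}
Under \eqref{eq:mirror-map}, the product $\star^B$ is the quantum product of $Y$.
\end{theorem}
\begin{proof}
Formula \eqref{eq:trilog} gives (a) of Proposition~\ref{prop:char}, and (b) for classes with no initial curve. Let $\beta$ be any other class in (b). Since $\tau-\hat\tau$ is holomorphic in $\epsilon$, the analogues of $\epsilon$ formed from the $q_C$ are coordinates on the $\epsilon$-space. Their monomials have nonincreasing exponents along each arm, so $q^\beta$ is not among them. Proposition~\ref{prop:periods} for $F=\OO_Z$ gives $\eta(\Gh1_E,J^B_\beta)=0$. Let $z\to\infty$ and use \eqref{eq:J} to obtain $N^B_\beta\,\beta(1_E)=0$. As $\beta(1_E)=d_1/\nu$, this proves (b).

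The period $I_{\Gamma_0}$ is holomorphic at $\hbar=d$, so $\sum_P(A/A_P)^d\Res_{\hbar=d}I_P=0$. For $P=p_j$ we have $A/A_P=\qh_{E_1}^{m_1}\cdots\qh_{E_j}^{m_j}$. Rewrite the identity in the coordinates $q$, using \eqref{eq:periods}, and take the logarithm-free coefficient of $q_C^d$ for an initial curve $C$. Only $E$ and the outer end of $C$ contribute, and the resulting identity is (c).
\end{proof}

For $F\in K_Z^T(Y)$, follow \cite{FLYZ,FL} in setting
\[
 \kappa_z(F)=z^3\,\Gamma(1-w\hbar)\,\Gh\,\ch(F),\qquad Z_F=\eta(\kappa_z(F),\J),
\]
where $\J$ belongs to the quantum product of $Y$.
\begin{theorem}\label{thm:gamma}
We have $Z_F=2\pi\cc z\int_{\mir_Z(F)}e^{-W/z}dy$, as meromorphic functions of $z\in\C^*$.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:zero}, $\J=\J^B$. Pushing forward by $i$ multiplies $\ch$ by $1-\mathsf q^{-w}$. Hence \eqref{eq:periods} and the reflection formula give
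\[
 Z_F=(1-\mathsf q^{-w})\,\Gamma(w\hbar)\Gamma(-w\hbar)\,I_{\mir_Z(F)}
 =-\frac{2\pi i}{w\hbar}\,e^{-\pi iw\hbar}\,I_{\mir_Z(F)}.\qedhere
\]
\end{proof}

\subsection{Equality of the calibrations}
\begin{theorem}\label{thm:R}
With the same choice of the $v_\alpha$ on both sides, $R^Y=R^B$.
\end{theorem}
\begin{proof}
We first show that the coefficients of $R^Y$ converge. Consider the ring of holomorphic functions on a small polydisk in $(Q^{1/4},\bq)$, with $Q$ inverted. By the proof of Proposition~\ref{prop:large}, it contains the entries of $\Psi^{\pm1}$ and $\delta U$. For $\alpha\ne\gamma$, some derivative of $U_\alpha-U_\gamma$ is a unit in it. At each order in $z$, equation \eqref{eq:flat} determines the off-diagonal entries of $R^Y$ in this ring, and then the derivatives $q_C\partial_{q_C}$ of the diagonal entries. Termwise integration preserves the ring, so induction proves convergence.

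Put $D=(R^Y)^{-1}R^B$. Both matrices solve \eqref{eq:flat}, so $z\,\delta D=[\delta U,D]$. Induction on the power of $z$ shows that $D$ is diagonal and constant. It suffices to compare diagonal entries as $\bq\to0$ with $Q$ fixed.

Let $s_\alpha$ be the critical point over $u_\alpha$. Let $\xi^\circ$ be $c_\alpha/(s/s_\alpha-1)$ on its component and zero on the others, where $c_\alpha=(d\log s/d\rho)|_{\rho=0}$. Then $\xi_\alpha=\xi^\circ+f$, where $f$ is given by Lemma~\ref{lem:RH} with data $\chi(\xi^\circ)$ and $\phi(\xi^\circ)$. If $s_\alpha\in\Sigma_0$, the first datum vanishes. The second is the contour integral in \eqref{eq:K} with $\xi^\circ$ in place of $G_0\chi$, and it stays bounded. Since $K_1\to0$, we get $f_0\to0$. If $s_\alpha\in\Sigma_i$ with $i\ge1$, the data are $\xi^\circ(s_i(\lambda))$ and $0$. They are bounded, so $f_i=O(A/s)$ tends to zero near $s_\alpha$. Thus $R^B_{\alpha\alpha}$ tends to the corresponding entry for the limiting rational curve with its standard kernel.

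For an isolated point with positive weights $(a_p,b_p)$, that curve is $\sigma^{-a_p}(1+\sigma)^w$. On it $\xi^\circ dW=\sqrt{\nu wa_p/b_p}\,d\sigma/(\sigma(1+\sigma))$. Integration over the positive axis gives
\[
 R^B_p(-z)\sim\sqrt{\frac{a_pb_p\hbar}{2\pi w}}
 \Bigl(\frac{w^w}{a_p^{a_p}b_p^{b_p}}\Bigr)^{\hbar}\frac{\Gamma(a_p\hbar)\Gamma(b_p\hbar)}{\Gamma(w\hbar)} .
\]
Stirling's series turns this into \eqref{eq:point-R}. The coefficients on both sides are rational in the weights, so the identity also holds when one weight is negative.

For a central curve we use \cite[Section~3.4.2]{FL}, deduced there from \cite[Theorem~7.1]{FLZ}. It states that the calibration of $\PP^1$ twisted by $\OO(-2)_\nu\oplus\OO_{-\nu}$ is the stationary-phase matrix of $\nu\log((1+\sigma)(1+Q/\sigma))$ with the standard kernel. The Morse coordinate used there is $i\rho$, and the resulting matrix is \eqref{eq:RB}. Therefore $D=I$.
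\end{proof}

\section{Descendants and free energies}
Write $R=R^Y=R^B$. We now compare graph sums, as in \cite{DOSS,FLZ,FL}.

\subsection{The leaf substitution}
Let $\dbl{\cdots}_{g,n}$ denote the descendant correlators of $Y$, summed over degrees and additional insertions of $\tau$. Let $\Omega^{Y,\tau}$ be the shifted CohFT. Define $S_\tau$ by $\eta(X,S_\tau(z)X')=\eta(X,X')+\dbl{X,X'/(z-\psi)}_{0,2}$.

\begin{theorem}\label{thm:desc}
For $n>0$ and $2g-2+n>0$, the differential $\omega_{g,n}$ extends from the critical disks to the $\mathbb V^{\boxtimes n}$-valued form
\begin{equation}\label{eq:ancestors}
 \omega_{g,n}=\sum_{\alpha_j,k_j}\Bigl(\int_{\M_{g,n}}
 \Omega^{Y,\tau}_{g,n}(\eh_{\alpha_1},\dots,\eh_{\alpha_n})\prod_j\psi_j^{k_j}\Bigr)
 \bigotimes_jd\xi_{\alpha_j}^{k_j}.
\end{equation}
For $X_1,\dots,X_n\in H[z]$, the substitution
\begin{equation}\label{eq:dictionary}
 d\xi_\alpha^k\longmapsto[z^k]\,\eta\bigl(\eh_\alpha,S_\tau(z)X_j(z)\bigr)
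\end{equation}
in the $j$th factor sends $\omega_{g,n}$ to $\dbl{X_1(\psi_1),\dots,X_n(\psi_n)}_{g,n}$.
\end{theorem}
\begin{proof}
Write $\cc y_{(\alpha)}=\sum_jh_{\alpha,j}\rho^j$ and $\hat y_\alpha(z)=\sum_k(2k+1)!!\,h_{\alpha,2k+1}z^k$. Let $\mathsf E^{kj}_{\alpha\gamma}$ be $(2k-1)!!(2j-1)!!$ times the coefficient of $\rho^{2k}\rho'^{2j}d\rho\,d\rho'$ in the regular part of $\omega_{0,2}$. By \cite[Theorem~3.7]{DOSS} and \cite{Eynard}, $\omega_{g,n}$ is a sum of $\psi$-integrals over stable graphs with vertices labeled by $\alpha$. The weights are as follows.
\begin{itemize}
\item A vertex of genus $g'$ and valence $n'$ has weight $v_\alpha^{2-2g'-n'}$.
\item An edge has weight $\mathsf E(\psi,\psi')=\sum\mathsf E^{kj}\psi^k\psi'^j$.
\item An ordinary leaf has weight $d\theta_\alpha(\psi)=\sum d\theta_\alpha^k\psi^k$.
\item A dilaton leaf has weight $\psi(v_\alpha-\hat y_\alpha(\psi))$.
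\end{itemize}
Here we used the Cauchy formula $d\theta_\alpha^k=-(2k-1)!!\Res_{\rho=0}\rho^{-2k-1}B(\cdot,\rho)_{(\alpha)}$. It also gives
\[
 (\theta_\alpha^k)_{(\gamma)}=\delta_{\alpha\gamma}\zeta_k+\sum_{j\ge0}(-1)^j\mathsf E^{kj}_{\alpha\gamma}\zeta_{-1-j}.
\]

For $k=0$ this says $R(-z)=I-z\mathsf E(0,z)$. Comparing principal parts gives $-d\theta^k/dW=\theta^{k+1}+\mathsf E^{k0}\theta^0$. The regular parts then give $\mathsf E^{k+1,j}+\mathsf E^{k,j+1}+\mathsf E^{k0}\mathsf E^{0j}=0$. By symmetry of $B$, this sums to
\[
 (z+z')\,\mathsf E(z,z')=I-R(-z)^TR(-z').
\]
In particular $R(-z)^T=R(z)^{-1}$. Principal parts also give $\xi^k=\sum_{m\le k}R_m\theta^{k-m}$, so $\theta(\psi)=R(\psi)^{-1}\sum_k\xi^k\psi^k$. The last identity in \eqref{eq:rauch} gives $\hat y(z)=R(z)^{-1}v$.

These are the edge, leaf and translation terms of Givental--Teleman reconstruction \cite{GivQ,Teleman}, which proves \eqref{eq:ancestors}. The forms $d\xi_\alpha^k$ have independent principal parts, so \eqref{eq:dictionary} is well defined. The last assertion is the ancestor--descendant relation \cite[Theorem~5.1]{GivQ}, which replaces $X$ by $[S_\tau X]_+$.
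\end{proof}

\subsection{The free energies}
\begin{theorem}\label{thm:free}
For $g\ge2$ and local primitives $d\Phi_\gamma=\omega_{0,1}$,
\[
 F_g^{\rm GW}(Y):=\dbl{\ }_{g,0}=\frac1{2-2g}\sum_\gamma\Res_{\rho=0}\Phi_\gamma\,\omega_{g,1}.
\]
\end{theorem}
\begin{proof}
By \eqref{eq:rauch}, $\cc y_{(\gamma)}=-\sum_m(R_m^Tv)_\gamma\zeta_{-1-m}$. Also $\Res\zeta_j\zeta_k\,dW=(-1)^k\delta_{j+k,0}$. Integration by parts gives
\[
 \sum_\gamma\Res\Phi_\gamma\,d(\xi_\alpha^k)_{(\gamma)}
 =\sum_{m+m'=k-1}(-1)^{m+1}(R_{m'}R_m^Tv)_\alpha=-\delta_{k1}v_\alpha .
\]
By \eqref{eq:ancestors} and the dilaton equation, the sum of residues is $-\int\psi_1\Omega_{g,1}^{Y,\tau}(1)=(2-2g)F_g^{\rm GW}(Y)$.
\end{proof}

\subsection{Gamma descendants}
The last step uses the integration by parts of \cite{FLYZ,FL}.
\begin{theorem}\label{thm:gamma-desc}
For $F_1,\dots,F_n\in K_Z^T(Y)$, with $n>0$ and $2g-2+n>0$,
\[
 \dbl{\frac{\kappa_{z_1}(F_1)}{z_1(z_1+\psi_1)},\dots,\frac{\kappa_{z_n}(F_n)}{z_n(z_n+\psi_n)}}_{g,n}
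 =(2\pi)^n\int_{\prod_j\mir_Z(F_j)}e^{-\sum_jW(\lambda_j)/z_j}\,\omega_{g,n}.
\]
Here $\lambda_j$ is the $j$th integration variable, and the $j$th cycle is taken at $\mathsf q=e^{2\pi i\nu/z_j}$.
\end{theorem}
\begin{proof}
For the input $\kappa_z(F)/(z(z+\psi))$, the substitution \eqref{eq:dictionary} sends $d\xi_\alpha^k$ to
\[
 (-1)^kz^{-k-2}\,\eta\bigl(\eh_\alpha,S_\tau(-z)\kappa_z(F)\bigr)
 =(-z)^{-k-1}v_\alpha^{-1}\frac{\partial Z_F}{\partial U_\alpha}.
\]
By Theorem~\ref{thm:gamma} and \eqref{eq:rauch}, this equals $2\pi(-z)^{-k}\int_{\mir_Z(F)}e^{-W/z}d\xi_\alpha$. Integrating by parts $k$ times turns it into $2\pi\int_{\mir_Z(F)}e^{-W/z}d\xi_\alpha^k$. Apply this to each factor of the finite sum \eqref{eq:ancestors}.
\end{proof}

\end{document}
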